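\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{corx}{Corollary}
\numberwithin{equation}{section}

\newcommand{\vs}{\vspace{6pt}}
\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\bd}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rim}{rim}

\begin{document}

\title[Rigidity of infinitely connected Fatou components]{On the conformal rigidity of infinitely connected Fatou components}
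\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $U$ and $V$ be infinitely connected invariant Fatou components of rational maps $f$ and $g$. With no assumption on the critical orbits, we show that the dynamics is encoded in the conformal structure of these domains:

\begin{enumerate}[leftmargin=*]
\item[$\bullet$]
Every proper holomorphic map $U \to V$, followed by a suitable iterate of $g$, semiconjugates an iterate of $f$ to an iterate of $g$.

\item[$\bullet$]
Up to composition with the dynamics there are only finitely many such maps, and the conformal automorphism group of $U$ is finite.

\item[$\bullet$]
For polynomials with disconnected Julia sets, a conformal isomorphism between the basins of infinity, even one defined only around a single component of the filled Julia set, sends external rays to external rays.
\end{enumerate}

We also determine all proper holomorphic self-maps of such a polynomial basin. Given the degree, its conformal type determines the dynamics on it up to a finite group of rotations.
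\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

When the Julia set of a polynomial is connected, the basin of infinity is a disk and its conformal type carries no information. This paper shows that in the disconnected case the basin, as an abstract Riemann surface, determines the point at infinity, the external rays and essentially the map itself. The underlying rigidity holds for every infinitely connected invariant Fatou component of a rational map. \vs

Let $P$ be a monic polynomial with disconnected filled Julia set $K_P$, and let $U_P=\Chat \sm K_P$. Petersen and Zakeri \cite{PZ} attach to each non-degenerate periodic component $K$ of $K_P$ the set $I_K$ of angles of the smooth or broken external rays which accumulate on it, and relate these rays to those of the renormalization of $P$ at $K$ (see \cite{L2,IW} for extensions). DeMarco and Pilgrim \cite{DP1,DP2} classify the systems $P:U_P \to U_P$ up to conformal conjugacy. For rational maps, the conformal conjugacy class of an infinitely connected attracting or parabolic basin has a unique model \cite{CP,PT,GGP1,GGP2}. In all of this work the dynamics is part of the data. We prove that it can be recovered from the surface. Definitions are collected in \S\ref{sec:prelim}, the tools are developed in \S\ref{sec:skel}--\S\ref{sec:fin}, and the theorems are proved in \S\ref{sec:AB}--\S\ref{sec:D}.

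\begin{thmx}[Proper maps are dynamical]\label{A}
Let $U=f(U)$ and $V=g(V)$ be infinitely connected Fatou components of rational maps $f$ and $g$. For every proper holomorphic map $\varphi:U \to V$ there are integers $m \geq 0$ and $a,b \geq 1$ such that $\chi=g^{\circ m} \circ \varphi$ satisfies
$$
\chi \circ f^{\circ a} = g^{\circ b} \circ \chi \qquad \text{in } U.
$$
\end{thmx}

In particular this applies to conformal isomorphisms. If $\varphi$ exists, then $(\deg f|_U)^a=(\deg g|_V)^b$, and since $\chi$ is proper the basins $U,V$ are both attracting or both parabolic. In the attracting case the multipliers of the fixed points satisfy $\lambda_g^b=\lambda_f^{ak}$, where $k$ is the local degree of $\chi$ at the fixed point. Thus the conformal type alone tells whether an infinitely connected basin is superattracting, geometrically attracting or parabolic. \vs

The factor $g^{\circ m}$ cannot be omitted. The map $f(z)=2(z+1/z)$ has a Cantor Julia set, whose complement $U$ is the basin of $\infty$. Since $f(1/z)=f(z)$, the involution $z \mapsto 1/z$ is an automorphism of $U$. It moves the only periodic point of $f$ in $U$, so it does not semiconjugate any two iterates of $f$. \vs

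Call two proper holomorphic maps $\varphi,\varphi':U \to V$ \bit{equivalent} if $g^{\circ m} \circ \varphi \circ f^{\circ n} = g^{\circ m'} \circ \varphi' \circ f^{\circ n'}$ for some $m,n,m',n' \geq 0$.

\begin{thmx}[Finiteness]\label{B}
For $U,V$ as in Theorem \ref{A}, the proper holomorphic maps $U \to V$ form finitely many equivalence classes. The group $\Aut(U)$ of conformal automorphisms of $U$ is finite.
\end{thmx}

For polynomials, a neighborhood of a single component is already rigid. We write $G_P$ for the Green's function of $U_P$ with pole at $\infty$.

\begin{thmx}[Local rigidity of rays]\label{C}
Let $P,Q$ be monic polynomials with disconnected filled Julia sets. Let $\Delta \subset \CC$ be a bounded Jordan domain which meets $K_P$ and whose boundary does not. If $\varphi:\Delta \sm K_P \to U_Q$ is holomorphic and $\varphi(z) \to K_Q$ as $z \to K_P$, then
$$
G_Q \circ \varphi = \alpha\, G_P
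$$
for a constant $\alpha>0$. In particular $\varphi$ sends field lines of $\nabla G_P$ to field lines of $\nabla G_Q$. Moreover, the degrees of $P$ and $Q$ have a common power.
\end{thmx}

\begin{thmx}[Recovering the dynamics]\label{D}
Let $P,Q$ be monic polynomials with disconnected filled Julia sets.
\begin{enumerate}
\item[(i)] Every conformal isomorphism $\varphi:U_P \to U_Q$ fixes $\infty$ and is a rotation in the B\"ottcher coordinates. The group $\Aut(U_P)$ is finite cyclic.
\item[(ii)] There is a proper holomorphic map $R:U_P \to U_P$ such that the proper holomorphic self-maps of $U_P$ are exactly the maps $\sigma \circ R^{\circ n}$ with $\sigma \in \Aut(U_P)$ and $n \geq 0$.
\item[(iii)] If $\varphi$ is as in \textup{(i)} and $\deg P=\deg Q$, then $\varphi^{-1} \circ Q \circ \varphi=\sigma \circ P$ for some $\sigma \in \Aut(U_P)$.
\end{enumerate}
\end{thmx}

The components of $K_P$ are the ends of $U_P$, and a ray accumulates on a component exactly when it converges to the corresponding end. Hence the angle sets of \cite{PZ} are conformal invariants:

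\begin{corx}
For every conformal isomorphism $\varphi:U_P \to U_Q$ there is a $\tau \in \TT=\mathbb{R}/\mathbb{Z}$ such that $\varphi$ maps each smooth or broken ray at angle $\theta$ onto the ray of the same type at angle $\theta+\tau$. The induced bijection $K \mapsto K'$ between components satisfies $I_{K'}=I_K+\tau$.
\end{corx}

The closest earlier results concern maps which are holomorphic \emph{across} the Julia set. Polynomials with a common Julia set were described by Baker and Eremenko \cite{BE}, Beardon \cite{Be}, and Schmidt and Steinmetz \cite{SS}; Theorem \ref{D}(ii) is an intrinsic form of their description. The functional equation of Theorem \ref{A}, with $\varphi$ the identity, is of the type found by Levin and Przytycki \cite{LP} for rational maps with the same Julia set. Local biholomorphisms between Julia sets are studied by Levin \cite{L1}, Dujardin, Favre and Gauthier \cite{DFG}, and Ji and Xie \cite{JX}. Those results do not apply here, because our maps need not extend to the Julia set even continuously. For example, Branner and Hubbard \cite{BH} found copies of the Mandelbrot set consisting of cubic polynomials with conformally isomorphic basins, and the topology of the Julia set varies within each copy. \vs

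The overall scheme of the proof comes from \cite{L1,LP} and from the work of Bonk, Lyubich and Merenkov \cite{BLM} on carpets. One magnifies $\varphi$ by the dynamics and shows that only finitely many of the maps $g^{\circ m} \circ \varphi \circ f^{-n}$ are distinct. The new ingredient is a finiteness theorem which uses nothing outside $U$ (Theorem \ref{finite}). At hyperbolic distance $r$ from a base point, the magnified maps differ from local isometries by $O(e^{-cr})$. On a suitable skeleton of $U$ one always finds two short non-commuting loops within distance $O(\log r)$. Two nearby isometries which act in the same way on such loops must agree up to the exponentially small error, and over a distance $O(\log r)$ this error grows only polynomially. So two of our maps which are close on a large compact set can never drift apart, and this forces them to coincide. \vs

The local statement, Theorem \ref{C}, is proved only for polynomials, and we leave its analog for rational maps open. Our results identify rays intrinsically; they do not decide which rays land on a component that is not locally connected.

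\section{Preliminaries}\label{sec:prelim}

Standard facts on iteration can be found in \cite{M}. Throughout the paper $U=f(U)$ and $V=g(V)$ are infinitely connected Fatou components of rational maps, with chosen base points $o=o_U$ and $o_V$. Each of them is an attracting or parabolic basin. The restriction $f:U \to U$ is proper of some degree $d \geq 2$. \vs

\noindent
\textit{Convention.} Preimages under $f$ are always taken in $U$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Ends and pieces}

For a domain $W \subset \Chat$, let $\wh W$ be the space obtained from $\Chat$ by collapsing each component of $\Chat \sm W$ to a point. By Moore's theorem it is a sphere. The points of $\wh W \sm W$ are the \bit{ends} of $W$. Each end has arbitrarily small disk neighborhoods bounded by Jordan curves in $W$.

\begin{lemma}\label{branched}
A proper holomorphic map $\varphi:W \to W'$ of degree $N$ between domains in $\Chat$ extends to a branched covering $\wh\varphi:\wh W \to \wh{W'}$ of degree $N$. In particular $\wh\varphi$, and hence $\varphi$, has at most $2N-2$ critical points.
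\end{lemma}

\begin{proof}
Since $\varphi$ is proper, it has a continuous extension which sends ends to ends. Let $x$ be an end and let $O$ be a disk neighborhood of $x$ with $\bd O \subset W$. Take a disk neighborhood $O'$ of $\wh\varphi(x)$ with $\bd O' \subset W'$ which misses $\varphi(\bd O)$. Some component of $\varphi^{-1}(O' \cap W')$ meets $O$. It is then contained in $O$, and it maps onto $O' \cap W'$. Hence $\wh\varphi(O) \supset O'$, and $\wh\varphi$ is open. The same argument, applied to disjoint neighborhoods of the points in a fiber, shows that a fiber has at most $N$ points. By Sto\"ilow's theorem an open finite-to-one map between spheres is a branched covering. The Riemann--Hurwitz formula gives the last claim.
\end{proof}

A \bit{piece} of $U$ is a domain $A=U \cap \Delta$, where $\Delta$ is a Jordan domain with smooth boundary in $U$ such that $\Delta \cap \bd U \neq \emptyset$ and $o \notin \overline\Delta$. The curve $\rim A=\bd\Delta$ is the \bit{rim} of $A$. The image of $\Delta$ in $\wh U$ is a disk, and the ends in this disk are called the ends of $A$. A holomorphic map $\psi:A \to V$ is \bit{admissible} if $\psi(z) \to \bd V$ as $z \to \bd U$. Such a map extends continuously to the ends of $A$ and sends them to ends of $V$.

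\subsection{Green's function and the hyperbolic metric}

We use hyperbolic metrics of curvature $-1$. We write $\|z\|=\dist_U(o,z)$, and $B(\rho)$ for the hyperbolic ball of radius $\rho$ about $0$ in $\DD$. Let $G_U$ and $G_V$ be the Green's functions with poles at the base points. Julia sets are uniformly perfect \cite{MR,H}. We need the following standard consequences (see \cite{Po}), which hold for both $U$ and $V$.

\begin{enumerate}
\item[(H1)] $G_U(z) \to 0$ as $z \to \bd U$. Thus the sets $\{G_U \geq t\}$, $t>0$, are compact.
\item[(H2)] There is an $\iota \in\, ]0,1/2[$ such that every non-trivial deck transformation of the universal covering $\DD \to U$ moves every point by more than $3\iota$. We use the same $\iota$ for $U$ and $V$.
\item[(H3)] The density of the hyperbolic metric with respect to the spherical one is at least a constant times the reciprocal of the spherical distance to $\bd U$.
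\end{enumerate}

By the maximum principle, if two harmonic functions on a piece are continuous up to the rim and tend to $0$ at $\bd U$, then an inequality between them on the rim holds on the whole piece.

\subsection{The dynamics in a basin}

There is a constant $C$ such that
\begin{equation}\label{drift}
\|f^{\circ j}(o)\| \leq C\big(1+\|f^{\circ n}(o)\|\big) \qquad \text{for } 0 \leq j \leq n.
\end{equation}
In the attracting case the left side is bounded. In the parabolic case $\|f^{\circ j}(o)\|$ is comparable to $\log j$ for large $j$. The upper bound holds because the orbit eventually moves by unit translations in a half-plane embedded in $U$. The lower bound follows from (H3), since the orbit approaches the parabolic point like a negative power of $j$. \vs

Fix a simply connected domain $\Pi \subset V$ with $g(\Pi) \subset \Pi$ into which every compact subset of $V$ is eventually mapped. We may take a small disk about the attracting point, or an attracting petal.

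\begin{lemma}\label{onto}
Let $\psi:A \to V$ be admissible and continuous up to the rim, with $\psi(\rim A) \subset V$. For all large $m$, the image of $g^{\circ m} \circ \psi$ contains $V \sm \Pi$, and this map sends the ends of $A$ onto the set of all ends of $V$.
\end{lemma}

\begin{proof}
Set $\chi=g^{\circ m} \circ \psi$. For large $m$ the continuum $\chi(\rim A)$ lies in a closed Jordan disk $H \subset \Pi$. The set $V \sm H$ is connected, and $\chi:\chi^{-1}(V \sm H) \to V \sm H$ is a proper holomorphic map with non-empty domain. Hence it is onto. Every end of $V$ is a limit of points of $V \sm H$, and a subsequence of their preimages converges to an end of $A$.
\end{proof}

Taking $V=U$, $g=f$ and $\psi$ the inclusion, we see that every piece has infinitely many ends.

\section{A skeleton for $U$}\label{sec:skel}

\subsection{Seeds and their copies}\label{seeds}

Let $Y$ be the closure in $U$ of the union of the forward orbits of $o$ and of the critical points of $f|_U$. It is countable, $f(Y) \subset Y$, and it accumulates on at most one end. Set $U^*=U \sm Y$. The map $f^{\circ j}:U \sm f^{-j}(Y) \to U^*$ is a covering whose domain lies in $U^*$. The Schwarz lemma gives the following \bit{lifting principle}: a path in $U^*$ can be lifted under $f^{\circ j}$ from any preimage of its initial point, and the hyperbolic length of the lift in $U^*$, and hence in $U$, is at most the length of the path in $U^*$. \vs

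Choose $2d+1$ pieces whose closures are pairwise disjoint and miss $Y$. We call them \bit{seeds}. On the rim of each seed choose a base point. Choose also two smooth loops at this point, in the closure of the seed, which go once around two disjoint subpieces. We arrange that some end of the seed lies in neither subpiece. \vs

The seeds are the \bit{copies} of generation $0$. Suppose $A$ is a copy of generation $k$. Its closure misses $Y$, so it contains no critical value of $f|_U$. If in addition no end of $A$ is a critical value of $\wh f$, then the corresponding closed disk in $\wh U$ has $d$ homeomorphic lifts. They give $d$ pieces which map conformally onto $A$, and these are declared to be copies of generation $k+1$. \vs

Copies of the same generation are disjoint. By Lemma \ref{branched} their number $n_k$ satisfies $n_{k+1} \geq d(n_k-2d+2)$, that is, $n_{k+1}-2d \geq d(n_k-2d)$. Therefore
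\begin{equation}\label{many}
n_k \geq d^k.
\end{equation}
(This way of counting inverse branches is due to Lyubich \cite{Ly}.) Every copy inherits a base point and two loops from its seed. By the lifting principle, its rim and its loops have length bounded independently of the copy. The two loops are independent in the homology of $U$, so they do not commute in the free group $\pi_1(U)$.

\subsection{Construction of the skeleton}

In the attracting case let $x_0$ be any point of $U^*$. In the parabolic case we choose $x_0$ as follows. Normalize the Fatou coordinate $\Phi:U \to \CC$, with $\Phi \circ f=\Phi+1$, so that $\operatorname{Im}\Phi<0$ on $Y$ and so that $\Phi$ has an inverse branch $\Psi$ mapping $\{\operatorname{Re} w>0\}$ onto an attracting petal. By repeated lifting under $f$, the branch $\Psi$ extends to
$$
S=\{\operatorname{Re} w>0\} \cup \{\operatorname{Im} w>0\},
$$
with $f(\Psi(w))=\Psi(w+1)$. Set $x_0=\Psi(i)$. \vs

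Let $\Gamma \subset U^*$ be a connected finite union of compact smooth arcs which contains $x_0$, the set $f^{-1}(x_0)$, and the loops of all seeds. In the parabolic case we also require $\Gamma \supset \Psi([i-1,i])$. Define
$$
\Gamma_n=f^{-n}(\Gamma), \qquad X_n=\bigcup_{j \leq n}\Gamma_j, \qquad X=\bigcup_{n \geq 0}\Gamma_n.
$$
We call $X$ the \bit{skeleton}. The iterates of $f$ converge locally uniformly in $U$ to a point outside $\Gamma$, so each compact subset of $U$ meets only finitely many $\Gamma_n$.

\begin{lemma}\label{climb}
Every $z \in \Gamma_n$ with $n \geq 1$ can be joined to a point of $\Gamma_{n-1}$ by a path in $\Gamma_n$ whose length in $U^*$ is at most $C$. In particular $\|z\| \leq C(n+1)$ on $\Gamma_n$.
\end{lemma}

\begin{proof}
Join $f^{\circ n}(z)$ to $x_0$ by a path of bounded length in $\Gamma$, and lift it from $z$. The endpoint $y$ of the lift satisfies $f^{\circ (n-1)}(y) \in f^{-1}(x_0) \subset \Gamma$.
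\end{proof}

\subsection{Short loops near the skeleton}

A short loop in $U$ may have only long lifts near a given point, because it may surround postcritical ends. The next lemma says that one never has to go far to find short loops.

\begin{lemma}\label{loops}
There is a constant $C_0$ with the following property. If $z \in \Gamma_n$ and $\|z\| \geq 2$, then there are an integer $k \leq C_0\log\|z\|$, a path of length at most $C_0\log\|z\|$ from $z$ to a point $p$, and two non-commuting loops at $p$ of length at most $C_0$, such that the path and the loops lie in $X_{n+k}$.
\end{lemma}

\begin{proof}
Fix $k \geq 1$ for the moment. Let $A$ be a copy of generation $k$. Its base point lies in $\Gamma_k$. By Lemma \ref{climb}, the point $f^{\circ n}(z) \in \Gamma$ can be joined to this base point by a path in $X_k$ of length at most $Ck$ in $U^*$. For $0 \leq j \leq n$, lift this path under $f^{\circ j}$ from $f^{\circ (n-j)}(z)$. We pull $A$ back along these lifts and obtain copies $A^0=A,A^1,\ldots$, where $A^j$ has generation $k+j$ and is based at the endpoint of the $j$-th lift. If this process reaches $j=n$, the last lift and the loops of $A^n$ lie in $X_{n+k}$. Otherwise it stops at some $j<n$ because an end of $A^j$ is a critical value of $\wh f$. We then say that $A$ is \emph{stopped} at $A^j$. We claim that
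\begin{equation}\label{stopped}
\#\{\text{stopped copies of generation } k\} \leq C(\|z\|+k).
\end{equation}
By \eqref{many}, this implies that some copy is not stopped for some $k=O(\log\|z\|)$, which proves the lemma. \vs

By the Schwarz lemma, $\|f^{\circ n}(o)\| \leq \|z\|+\|f^{\circ n}(z)\| \leq \|z\|+C$. Using \eqref{drift} we obtain
$$
\|f^{\circ j}(z)\| \leq \|z\|+\|f^{\circ j}(o)\| \leq C\|z\| \qquad (0 \leq j \leq n).
$$
So the rims of all the $A^j$ lie within distance $r=C(\|z\|+k)$ of $o$. \vs

Let $\xi$ be one of the at most $2d-2$ ends which are critical values of $\wh f$. Take a minimizing geodesic ray from $o$ to $\xi$, obtained as a limit of shortest paths from $o$ to points tending to $\xi$. If $\xi$ is an end of $A^j$, then $\rim A^j$ separates $o$ from $\xi$, so it meets the initial segment of length $r$ of this ray. The rims have bounded length. By (H2), only boundedly many free homotopy classes contain a loop of bounded length which meets a given segment of length $1$. Hence the rims in question belong to at most $Cr$ free homotopy classes. Homotopic rims cut off the same set of ends around $\xi$. Thus the pieces at which copies are stopped have at most $Cr$ different sets of ends. \vs

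It remains to see that each such set comes from boundedly many copies. Suppose $A$ and $B$ are stopped at $A^j$ and $B^l$, where $j \leq l$, and that these two pieces have the same ends. Applying $\wh f^{\,\circ (k+l)}$, we find that $\wh f^{\,\circ (l-j)}$ maps the ends of a seed onto the ends of a seed. No seed has all the ends of $U$, so Lemma \ref{onto} shows that $l-j$ is bounded. If $l=j$, then $A$ and $B$ have the same ends and so $A=B$. This proves \eqref{stopped}.
\end{proof}

\subsection{The skeleton is a set of uniqueness}

\begin{lemma}\label{unique}
Let $F$ be a bounded holomorphic function on a piece $A$. If $F(z) \to 0$ as $z \to \bd U$ within $X \cap A$, then $F=0$.
\end{lemma}

\begin{proof}
Let $\omega_N(z)$ be the probability that Brownian motion started at $z$ hits the closed set $E_N=\bigcup_{n \geq N}\Gamma_n=f^{-N}(X)$ before leaving $U$. Since $f:U \to U$ is proper, conformal invariance gives $\omega_N=\omega_0 \circ f^{\circ N}$. We claim that there is a $c>0$ such that
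\begin{equation}\label{hit}
\liminf_{N \to \infty}\omega_N(z) \geq 3c \qquad \text{for all } z \in U.
\end{equation}
In the attracting case this holds because $f^{\circ N}(z)$ tends to a point of $U$ and $\Gamma$ is not polar. In the parabolic case $X$ contains the image under $\Psi$ of the half-line $i+\,]-\infty,0]$, which is one side of the sector $S+i$ of opening $3\pi/2$. For large $N$ we have $f^{\circ N}(z)=\Psi(\Phi(z)+N)$, and the harmonic measure of this side in $S+i$ at $\Phi(z)+N$ tends to $1/3$. So \eqref{hit} holds in both cases. \vs

We may assume $|F| \leq 1$. The probability of hitting $\rim A$ from $z \in A$ is at most $C\,G_U(z)$, which is less than $c$ on a non-empty open subset of $A$. For $z$ in this subset and $N$ large, Brownian motion hits $E_N$ before leaving $A$ with probability at least $c$. As $\log|F|$ is subharmonic,
$$
\log|F(z)| \leq c\,\log \sup_{E_N \cap A}|F|.
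$$
The right side tends to $-\infty$. So $F$ vanishes on an open set, and hence on $A$.
\end{proof}

\section{A finiteness theorem}\label{sec:fin}

Fix a piece $A$ of $U$ and a number $L \geq 1$. Let $\FF(A,L)$ be the set of continuous maps $\chi:A \cup \rim A \to V$ which are holomorphic without critical points in $A$ and satisfy
$$
L^{-1}G_U \leq G_V \circ \chi \leq L\,G_U.
$$

\begin{theorem}\label{finite}
The set $\FF(A,L)$ is finite.
\end{theorem}

The proof uses two lemmas of hyperbolic geometry. In this section constants may depend on $A$ and $L$, but not on the members of $\FF(A,L)$.

\begin{lemma}\label{isom}
Let $\chi \in \FF(A,L)$ and let $p \in A$ with $\|p\|$ sufficiently large. Take universal coverings $\pi_U,\pi_V$ with $\pi_U(0)=p$. Then $\pi_U$ maps $B(\|p\|/16)$ into $A$, and for every lift $\wt\chi$ of $\chi \circ \pi_U$ to this ball there is an $M \in \Aut(\DD)$ such that
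$$
\dist_\DD(\wt\chi(\zeta),M(\zeta)) \leq e^{-\|p\|/16} \qquad \text{for } \zeta \in B(\|p\|/16).
$$
\end{lemma}

\begin{proof}
The set $Z=\chi(\rim A)$ lies in a fixed compact subset of $V$. Over $V \sm Z$ the map $\chi$ is a proper local homeomorphism, hence a covering. Suppose $z \in A$ and $\dist_V(\chi(z),Z) \geq \rho$. Then the local inverse of $\chi$ at $z$ lifts to a holomorphic map $B(\rho) \to \DD$ between universal covers centered at $\chi(z)$ and $z$. By the Schwarz lemma,
\begin{equation}\label{expand}
\|D\chi(z)\| \geq \tanh(\rho/2)
\end{equation}
in the hyperbolic metrics of $U$ and $V$. \vs

The points $z \in A$ with $\dist_V(\chi(z),Z) \leq 1$ satisfy $G_U(z) \geq L^{-1}G_V(\chi(z)) \geq c$, so they lie in a fixed compact subset of $U$. Take a shortest path from $\chi(p)$ to $Z$, stop it at distance $1$ from $Z$, and lift it from $p$. The lift ends in this compact set. By \eqref{expand} with $\rho=1$ it is at most $3$ times as long as the path. Hence
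$$
\|p\| \leq 3\dist_V(\chi(p),Z)+C.
$$
Set $\rho=\|p\|/4$ and $t=\tanh(\rho/2)$. For large $\|p\|$ we obtain $\dist_V(\chi(p),Z) \geq \rho$. Also $\pi_U(B(\rho)) \subset A$, because the rim is compact. \vs

After composing $\wt\chi$ with an automorphism of $\DD$ we may assume that $\wt\chi(0)=0$ and, by \eqref{expand}, that $\wt\chi'(0) \geq t$. The map $\psi(\zeta)=\wt\chi(t\zeta)$ sends $\DD$ into itself. So $1-\psi(\zeta)/\zeta$ has non-negative real part, and its value at $0$ lies in $[0,1-t^2]$. The Herglotz formula gives
$$
|\psi(\zeta)-\zeta| \leq \frac{2(1-t^2)}{1-|\zeta|}.
$$
We have $1-t \leq 2e^{-\rho}$, and $1-|\zeta| \geq e^{-\rho/4}$ on $B(\rho/4)$. Therefore $|\wt\chi(\zeta)-\zeta| \leq Ce^{-3\rho/4}$ on this ball, and
$$
\dist_\DD(\wt\chi(\zeta),\zeta) \leq Ce^{-\rho/2} \leq e^{-\rho/4}. \qedhere
$$
\end{proof}

\begin{lemma}\label{commute}
Let $\gamma_1,\gamma_2$ be non-commuting deck transformations of a universal covering $\DD \to U$ which move $0$ by at most $C_0$. Suppose $M \in \Aut(\DD)$ moves $0$ by at most $1$ and
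$$
\dist_\DD(M\gamma_j(\zeta),\gamma_jM(\zeta)) \leq \eta \qquad \text{for } \zeta \in B(1),\ j=1,2.
$$
Then $\dist_\DD(M(\zeta),\zeta) \leq C\eta\, e^{\rho}$ on $B(\rho)$ for every $\rho>0$, where $C$ depends only on $C_0$ and $\iota$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small, since the left side is at most $2\rho+1$. By (H2), the traces of $\gamma_1$, $\gamma_2$ and their commutator have absolute value at least $2\cosh\iota$. Together with the bound $C_0$, these conditions define a compact set of pairs. Each pair in this set consists of hyperbolic elements with no common fixed point, since a common fixed point would give the commutator trace $2$. So the four fixed points of $\gamma_1,\gamma_2$ are uniformly separated, and they depend on the pair in a uniformly Lipschitz way near this set. \vs

The hypothesis says that $M^{-1}\gamma_jM$ is $O(\eta)$-close to $\gamma_j$ in $\Aut(\DD)$. Hence $M^{-1}$ moves each of the four fixed points by $O(\eta)$, and $M$ is $O(\eta)$-close to the identity. Thus $M$ is the time one map of a Killing field of size $O(\eta)$ near $0$. The length of this field is $O(\eta e^\rho)$ on $B(\rho)$ and is constant along its trajectories.
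\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $r_0$ be a large constant, and consider the compact set
$$
K_0=\{z \in A: r_0/2 \leq \|z\| \leq r_0\}.
$$
The members of $\FF(A,L)$ are equicontinuous on $K_0$ by the Schwarz lemma, and they send it into a fixed compact subset of $V$. By the Arzel\`a--Ascoli theorem it suffices to prove the following: if $\chi_1,\chi_2 \in \FF(A,L)$ and the function
$$
\delta(z)=\dist_V(\chi_1(z),\chi_2(z))
$$
is less than $\iota$ on $K_0$, then $\chi_1=\chi_2$. The main point is the claim that
\begin{equation}\label{close}
\delta(z)<\iota \qquad \text{for all } z \in X \cap A \text{ with } \|z\| \geq r_0/2.
\end{equation}
Suppose this fails. Let $n$ be the least integer for which it fails at some $z \in \Gamma_n$, and put $r=\|z\|>r_0$. \vs

$\bullet$ \textit{Step 1. Finding loops on which the maps are close.} Let $\ell$ be the least integer greater than $C_0\log(2r)$. Since $r \leq C(n+1)$ and $r_0$ is large, $\ell \leq n$. Apply Lemma \ref{climb} $\ell$ times to join $z$ to a point $z' \in \Gamma_{n-\ell}$ by a path of length $O(\log r)$. Then apply Lemma \ref{loops} at $z'$. Since $2 \leq \|z'\| \leq 2r$, the integer $k$ in that lemma is less than $\ell$. We obtain a point $p$, two non-commuting loops at $p$ of length at most $C_0$ which lie in $X_{n-1}$, and a path from $p$ to $z$ of length at most $C_1\log r$. \vs

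For large $r_0$, the loops and the path lie in $\{\|\cdot\| \geq r/2\}$. So they miss the rim and are contained in $A$. By the minimality of $n$ we have $\delta<\iota$ on the loops. Follow the path from $p$, and cut it at the first point $z^*$ where $\delta(z^*)=\iota$. \vs

$\bullet$ \textit{Step 2. The two maps act in the same way on the loops.} Center the universal covering of $U$ at $p$. Choose lifts $\wt\chi_1,\wt\chi_2$ as in Lemma \ref{isom} with $\dist_\DD(\wt\chi_1(0),\wt\chi_2(0))=\delta(p)$. The lifts from $0$ of the path and of the loops lie in $B(r/32) \subset B(\|p\|/16)$. Along them $\delta \circ \pi_U \leq \iota$, while distinct lifts of a point of $V$ are more than $3\iota$ apart. By continuity, the distance between $\wt\chi_1$ and $\wt\chi_2$ equals $\delta \circ \pi_U$ all along these lifted curves. \vs

Let $\gamma$ be the deck transformation of $U$ given by either loop. There are deck transformations $\beta_1,\beta_2$ of $V$ with $\wt\chi_j \circ \gamma=\beta_j \circ \wt\chi_j$ on $B(2)$. The points $\beta_1\wt\chi_1(0)$ and $\beta_2\wt\chi_2(0)$ are the values of the two lifts at $\gamma(0)$, so they are at most $\iota$ apart. So are $\beta_2\wt\chi_2(0)$ and $\beta_2\wt\chi_1(0)$. Thus $\beta_2^{-1}\beta_1$ moves $\wt\chi_1(0)$ by at most $2\iota$, and (H2) gives $\beta_1=\beta_2=:\beta$. \vs

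$\bullet$ \textit{Step 3. The contradiction.} Let $M_1,M_2$ be the automorphisms given by Lemma \ref{isom}, and set $\eta=e^{-r/32}$ and $M=M_2^{-1}M_1$. Then $M$ moves $0$ by at most $\iota+2\eta \leq 1$, and
$$
\dist_\DD(M_j\gamma(\zeta),\beta M_j(\zeta)) \leq 2\eta \qquad \text{on } B(2).
$$
Since $\beta M_1=\beta M_2M$, it follows that for $\zeta \in B(1)$,
$$
\dist_\DD(M\gamma(\zeta),\gamma M(\zeta))=\dist_\DD(M_1\gamma(\zeta),M_2\gamma M(\zeta)) \leq 4\eta.
$$
This holds for both loops. Apply Lemma \ref{commute} at the lift of $z^*$, which is within $C_1\log r$ of $0$. We obtain
$$
\iota=\delta(z^*) \leq 2\eta+C\eta\, r^{C_1} \leq C\,r^{C_1}e^{-r/32}.
$$
This is impossible if $r_0$ is large enough. The claim \eqref{close} is proved. \vs

To finish, choose the coordinate on the target sphere so that $o_V=\infty$. The functions $G_V \circ \chi_j$ are bounded, so $F=\chi_1-\chi_2$ is a bounded holomorphic function on $A$. As $z \to \bd U$ in $X \cap A$, the points $\chi_1(z),\chi_2(z)$ tend to $\bd V$ and stay a bounded hyperbolic distance apart. By (H3), $F(z) \to 0$. Lemma \ref{unique} now gives $\chi_1=\chi_2$.
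\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{sec:AB}

We first show that the dynamics of $g$ magnifies any admissible map with small image to a member of one fixed finite set.

\begin{lemma}\label{magnify}
Let $A \subset A^+$ be pieces of $U$ with $\rim A \subset A^+$. There are constants $t_0,L,C_2$ with the following property. If $\psi:A^+ \to V$ is admissible, has no critical points, and $s=\sup_A G_V \circ \psi<t_0$, then there is an $m \geq 1$ such that
$$
g^{\circ m} \circ \psi \in \FF(A,L) \qquad \text{and} \qquad C_2^{\,m}s \geq t_0.
$$
\end{lemma}

\begin{proof}
Choose $t_0>0$ so small that $\{G_V>t_0\}$ contains the critical points of $g|_V$, the preimages of $o_V$ in $V$, and some point outside $\Pi$. By the maximum principle, $G_V \circ g \leq C_2\,G_V$ on $\{G_V \leq t_0\}$ for some $C_2$. By Lemma \ref{onto} there is a least $m \geq 1$ for which $\chi=g^{\circ m} \circ \psi$ satisfies $\sup_A G_V \circ \chi \geq t_0$. Then $C_2^{\,m}s \geq t_0$, the map $\chi$ has no critical points in $A$, and $G_V \circ \chi \leq C_2t_0$ on $A$. \vs

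The function $G_V \circ \chi$ is harmonic in $A$ and tends to $0$ at $\bd U$, so its supremum is attained on the rim. Hence the curve $\chi(\rim A)$ meets the compact set $\{G_V \geq t_0\}$. By the Schwarz lemma its length in $V$ is at most the length of $\rim A$ in the hyperbolic metric of $A^+$. So it lies in a compact subset of $V$ which does not depend on $\psi$. Thus $G_V \circ \chi$ and $G_U$ are uniformly comparable on the rim, and therefore on $A$.
\end{proof}

By \eqref{many} and K\"onig's lemma there is a sequence of copies $A_0,A_1,\ldots$, where $A_n$ has generation $n$ and $f$ maps $A_{n+1}$ conformally onto $A_n$. Let $h_n:A_0 \to A_n$ be the inverse of $f^{\circ n}$, so that
\begin{equation}\label{chain}
h_n=f^{\circ (n'-n)} \circ h_{n'} \qquad \text{for } n \leq n'.
\end{equation}
The iterates of $f$ converge locally uniformly in $U$ to a point outside the closure of $A_0$, so the $A_n$ leave every compact subset of $U$. Put $A^+=A_0$, obtain $A$ by pushing the rim slightly inward, and let $L$ be given by Lemma \ref{magnify}. None of these choices involves $\varphi$. \vs

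Let $\varphi:U \to V$ be proper and holomorphic. By Lemma \ref{branched} it has finitely many critical points. So Lemma \ref{magnify} applies to $\varphi \circ h_n$ for all large $n$, and gives integers $m_n$ with
\begin{equation}\label{member}
g^{\circ m_n} \circ \varphi \circ h_n \in \FF(A,L).
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{finite}, the maps \eqref{member} coincide for two indices $n<n'$. Write $m=m_n$, $m'=m_{n'}$ and $a=n'-n$. By \eqref{chain},
$$
g^{\circ m} \circ \varphi \circ f^{\circ a}=g^{\circ m'} \circ \varphi
$$
on the open set $h_{n'}(A)$, and hence on all of $U$. Comparing degrees shows that $b=m'-m \geq 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Assign to each proper map one of the members \eqref{member} of $\FF(A,L)$. Suppose $\varphi$ and $\varphi'$ receive the same member, say $g^{\circ m} \circ \varphi \circ h_n=g^{\circ m'} \circ \varphi' \circ h_{n'}$ with $n \leq n'$. As above, $g^{\circ m} \circ \varphi \circ f^{\circ (n'-n)}=g^{\circ m'} \circ \varphi'$ in $U$. So the number of equivalence classes is at most the cardinality of $\FF(A,L)$. \vs

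Now take $V=U$, $g=f$, and suppose that $\sigma_1,\sigma_2,\ldots$ are distinct automorphisms of $U$. Since $\pi_1(U)$ is not abelian, $\Aut(U)$ acts properly discontinuously, so $\sigma_j \to \bd U$ locally uniformly. Of two given seeds, at most one has an image under $\sigma_j$ which contains $o$. After passing to a subsequence, there is a seed $B^+$ with $o \notin \sigma_j(B^+)$ for all $j$. By the maximum principle,
$$
\sup_{B^+}\, G_U \circ \sigma_j=\max_{\rim B^+} G_U \circ \sigma_j \to 0.
$$
Apply Lemma \ref{magnify} to $B^+$ and a slightly smaller piece. It gives integers $m_j \to \infty$ such that the restrictions of the maps $f^{\circ m_j} \circ \sigma_j$ to this piece belong to a fixed finite set. By the identity theorem only finitely many of these maps are distinct on $U$. This is impossible, since their degrees $d^{m_j}$ tend to infinity.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{sec:C}

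We now take $U=U_P$ and $V=U_Q$, with both base points at $\infty$. These domains are infinitely connected. Let $D$ and $E$ be the degrees of $P$ and $Q$, so that $G_P \circ P=D\,G_P$ and $G_Q \circ Q=E\,G_Q$. We extend $G_P$ by zero on $K_P$. \vs

Choose $s>0$ smaller than the potential of every escaping critical point of $P$, and such that all the numbers $s/D^n$ are regular values of $G_P$. The components of $\{G_P<s/D^n\}$ are smooth Jordan domains, which we call the \bit{disks of depth $n$}. Each disk of depth $n+1$ is compactly contained in a disk of depth $n$, and $P$ maps it properly onto a disk of depth $n$. The degree of this map is at most $D-1$, because an escaping critical point lies outside all the disks. \vs

The next lemma rests on a familiar estimate of the harmonic measure of these disks (compare \cite{DM}).

\begin{lemma}\label{nested}
Let $\Delta$ be as in Theorem \ref{C}. There are a disk $\Delta^+$ of some depth $k$ and an infinite set of integers $n$, each with a univalent branch $h_n:\Delta^+ \to \Delta$ of $P^{-n}$, such that the disks $h_n(\Delta^+)$ are nested.
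\end{lemma}

\begin{proof}
Let $\mu$ be the harmonic measure of $K_P$ at $\infty$. It is $P$-invariant and its support is $\bd K_P$, so $\mu(\Delta)>0$. If $P$ maps a disk $\Delta'$ onto $\Delta''$ with degree $j$, then $\mu(\Delta')=(j/D)\,\mu(\Delta'')$. So a disk of depth $n$ has measure at most $(1-1/D)^n$. Let $Z_n$ be the union of the disks of depth $n$ which contain a critical point of $P$. Then $\sum\mu(Z_n)<\infty$, and we fix $k$ with $\sum_{n>k}\mu(Z_n)<\mu(\Delta)/2$. \vs

For every $n$, the set of points $x \in \Delta \cap K_P$ such that
$$
P^{\circ j}(x) \notin Z_{n+k-j} \qquad \text{for } 0 \leq j<n
$$
has measure at least $\mu(\Delta)/2$. Hence some $x$ belongs to infinitely many of these sets. For each such $n$, the disk of depth $n+k$ around $x$ is mapped by $P^{\circ n}$ conformally onto a disk of depth $k$. For large $n$ it misses $\bd\Delta$, and so it lies in $\Delta$. Infinitely many of these disks have the same image $\Delta^+$.
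\end{proof}

Let $\varphi$ be as in Theorem \ref{C}. The function $G_Q \circ \varphi-\alpha G_P$ is harmonic on the connected set obtained from $\Delta \sm K_P$ by removing the poles of $\varphi$. So it is enough to show that it vanishes on some open set for some $\alpha>0$. In particular we may shrink $\Delta$ slightly and assume that $\varphi$ is holomorphic across $\bd\Delta$. \vs

Then $\varphi$ has finitely many critical points. To see this, take a regular value $t>0$ of $G_Q$ smaller than its minimum on $\varphi(\bd\Delta)$. The set $\{0<G_Q<t\}$ has finitely many components, and $\varphi$ is proper over it. So its preimage has finitely many components, and Lemma \ref{branched} applies to each. The rest of $\overline\Delta \sm K_P$ is compact. \vs

Let $A^+=\Delta^+ \sm K_P$. Obtain a piece $A$ by pushing the rim of $A^+$ inward, so little that $A^+ \sm A$ misses the closures of the disks of depth $k+1$. For large $n$ in the infinite set of Lemma \ref{nested}, Lemma \ref{magnify} gives maps
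$$
\chi_n=Q^{\circ m_n} \circ \varphi \circ h_n \in \FF(A,L).
$$
The ratio $w=(G_Q \circ \varphi)/G_P$ satisfies
\begin{equation}\label{ratio}
w \circ h_n=\frac{D^n}{E^{m_n}} \cdot \frac{G_Q \circ \chi_n}{G_P} \qquad \text{on } A.
\end{equation}
By Theorem \ref{finite}, $\chi_n=\chi_{n'}$ for some $n<n'$. Set $B=h_n(A)$ and $B'=h_{n'}(A)$. The piece $B'$ and its rim are contained in $B$. By \eqref{ratio}, $w$ is bounded away from $0$ and $\infty$ on $B$, and
\begin{equation}\label{osc}
\frac{\sup_B w}{\inf_B w}=\frac{\sup_{B'} w}{\inf_{B'} w}.
\end{equation}

Let $\alpha=\sup_B w$. The harmonic function $\alpha G_P-G_Q \circ \varphi$ is non-negative on $B$. If it is not identically zero, it is positive, so $w \leq \alpha'<\alpha$ on the compact set $\rim B'$. The maximum principle then gives $w \leq \alpha'$ on all of $B'$. Since $\inf_{B'}w \geq \inf_B w$, this contradicts \eqref{osc}. Hence $G_Q \circ \varphi=\alpha G_P$ on $B$, as required. Finally, with $w$ constant, \eqref{ratio} yields $D^{n'-n}=E^{m_{n'}-m_n}$. \qed

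\section{Proof of Theorem \ref{D}}\label{sec:D}

Let $\varphi:U_P \to U_Q$ be proper and holomorphic of degree $N$. By Theorem \ref{C} and analytic continuation, $G_Q \circ \varphi=\alpha G_P$ on all of $U_P$. So $\infty$ is the only preimage of $\infty$, and $\alpha=N$. Let $\mathfrak B_P,\mathfrak B_Q$ be the B\"ottcher coordinates. Since $G_P=\log|\mathfrak B_P|$ and $G_Q=\log|\mathfrak B_Q|$ near $\infty$, we conclude that
\begin{equation}\label{mono}
\mathfrak B_Q \circ \varphi=\lambda\,\mathfrak B_P^{\,N} \qquad \text{near } \infty, \text{ with } |\lambda|=1.
\end{equation}

(i) The first assertion is the case $N=1$ of \eqref{mono}. For $Q=P$ the map $\varphi \mapsto \lambda$ embeds $\Aut(U_P)$ in the circle group, and by Theorem \ref{B} the image is finite, hence cyclic. An isomorphism preserves the Green's function and the orientation. It therefore preserves field lines, the critical points of the Green's function, and left and right turns at these points. This gives the Corollary of \S\ref{sec:intro}, with $\lambda=e^{2\pi i\tau}$. \vs

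(ii) Let $\Sigma$ be the set of values of $G_P$ at its critical points in $\CC \sm K_P$. These points are the escaping critical points of $P$ and their iterated preimages, so $\Sigma$ is a non-empty finite union of geometric progressions with ratio $1/D$. Let $S$ be a proper holomorphic self-map of $U_P$ of degree $N \geq 2$. From $G_P \circ S=N\,G_P$ we see that the preimages under $S$ of a critical point of $G_P$ are again critical. Thus $\Sigma/N \subset \Sigma$. For $t \in \Sigma$, two of the numbers $t/N^j$ lie in the same progression, so $N$ and $D$ have a common power. Consequently all degrees of proper self-maps are powers of one integer, namely the least integer of which $D$ is a power. \vs

We claim that if $S,T$ are proper holomorphic self-maps with $\deg S \leq \deg T$, then
\begin{equation}\label{divide}
T=W \circ S
\end{equation}
for a proper holomorphic self-map $W$. Indeed, $\deg S$ divides $\deg T$, so by \eqref{mono} the map $T$ is constant on the fibers of $S$ near $\infty$. For $y \in \CC \sm K_P$ let $W(y)$ be the average of $T$ over $S^{-1}(y)$, counted with multiplicity. This function is holomorphic, and \eqref{divide} holds near $\infty$, hence everywhere. Since $S$ is onto and $T$ is proper, $W$ is a proper self-map of $U_P$ once we set $W(\infty)=\infty$. \vs

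Let $R$ be a proper holomorphic self-map of the least degree greater than $1$. By \eqref{divide} and induction on the degree, every proper holomorphic self-map has the form $\sigma \circ R^{\circ n}$ with $\sigma$ of degree $1$. \vs

(iii) Apply \eqref{divide} to $S=P$ and $T=\varphi^{-1} \circ Q \circ \varphi$. These maps have the same degree, so $W$ is an automorphism. \qed

\end{document}
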